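\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\bY}{\mathbf Y}
\newcommand{\eps}{\epsilon}

\begin{document}
\title{Counting closed geodesics without expansivity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Margulis asymptotic formula for free homotopy classes of closed geodesics on every closed manifold without conjugate points whose fundamental group is Gromov hyperbolic or, more generally, has a contracting element. We also prove it for every Riemannian metric on a closed orientable surface of genus at least $2$. For manifolds without conjugate points whose fundamental group is acylindrically hyperbolic, we obtain uniform counting bounds and show that arithmeticity is the only possible obstruction to the formula.
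\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}

Let $M$ be a closed connected Riemannian manifold of dimension at least $2$, with universal cover $X$ and deck group $\Gamma$. Write $P(t)$ for the set of free homotopy classes that contain a closed geodesic of length at most $t$. Write $h$ for the volume entropy, the exponential growth rate of balls in $X$. In the absence of conjugate points, $h$ is also the topological entropy of the geodesic flow \cite{FM}. Our subject is the formula
\begin{equation}\label{eqn:margulis}
\#P(t)\sim \frac{e^{ht}}{ht}\qquad (t\to\infty).
\end{equation}

Climenhaga, Knieper and War \cite{CKW} proved \eqref{eqn:margulis} for surfaces of genus at least $2$ without conjugate points. In higher dimensions they assumed in addition that $M$ carries a negatively curved metric, that geodesic rays diverge, and that there is a unique measure of maximal entropy, which is almost expansive. The first of these assumptions makes $\Gamma$ Gromov hyperbolic, and it turns out that nothing more is needed.

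\begin{theorem}\label{thm:hyp}
If $M$ has no conjugate points and $\Gamma$ is Gromov hyperbolic, then \eqref{eqn:margulis} holds.
\end{theorem}

In fact one hyperbolic direction suffices. An isometry $f$ of a geodesic space is \emph{contracting} if $n\mapsto f^no$ is a quasi-isometric embedding and the balls disjoint from the orbit $\langle f\rangle o$ have nearest point projections to it of uniformly bounded diameter.

\begin{theorem}\label{thm:contracting}
If $M$ has no conjugate points and some element of $\Gamma$ is contracting on $X$, then \eqref{eqn:margulis} holds.
\end{theorem}

A contracting element exists, whatever the metric, when $\Gamma$ is hyperbolic relative to proper subgroups \cite{GP}. One also exists for rank $1$ metrics of nonpositive curvature \cite{BeF}. On orientable surfaces we can drop the assumption on conjugate points.

\begin{theorem}\label{thm:surfaces}
Formula \eqref{eqn:margulis} holds for every Riemannian metric on a closed orientable surface of genus at least $2$.
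\end{theorem}

Our last result concerns acylindrically hyperbolic groups \cite{Os}. This class contains all of the groups above, and also the fundamental groups of non-geometric graph manifolds \cite{MO}.

\begin{theorem}\label{thm:acyl}
Suppose that $M$ has no conjugate points and $\Gamma$ is acylindrically hyperbolic. Then there is $C>1$ such that
\begin{equation}\label{eqn:unif}
C^{-1}\frac{e^{ht}}t\le \#P(t)\le C\frac{e^{ht}}t\quad\text{for all large }t.
\end{equation}
Moreover, exactly one of the following is true.
\begin{enumerate}
\item Formula \eqref{eqn:margulis} holds.
\item There are $\beta>0$ and $h'<h$ such that all but $O(e^{h't})$ classes in $P(t)$ have length in $\beta\Z$.
\end{enumerate}
\end{theorem}

\begin{remark}
We expect that the second alternative never occurs, but we can exclude it only when there is a contracting element. Some hypothesis on $\Gamma$ is necessary: for the product of a hyperbolic surface and a circle, $\#P(t)$ has order $e^{ht}/\sqrt t$. We prove nothing about error terms or about uniqueness of the measure of maximal entropy.
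\end{remark}

\subsection{History}

\subsubsection{Negative and nonpositive curvature}
Formula \eqref{eqn:margulis} is due to Huber \cite{Hu} for hyperbolic surfaces and to Margulis \cite{Mar} in variable negative curvature. Parry and Pollicott \cite{PP} gave a proof by zeta functions, and Lalley \cite{La} developed an approach through renewal theory. For rank $1$ manifolds of nonpositive curvature, Knieper \cite{K97} initiated the study of bounds like \eqref{eqn:unif}, and Ricks \cite{Ri} proved \eqref{eqn:margulis}. Wu \cite{Wu1} extended it to rank $1$ manifolds without focal points.

\subsubsection{No conjugate points}
Two papers after \cite{CKW} come closest to Theorem \ref{thm:hyp}. Wu \cite{Wu2} proved \eqref{eqn:margulis} for uniform visibility manifolds with continuous Green bundles and a hyperbolic closed geodesic. Knieper \cite{K25} proved it when $\Gamma$ is Gromov hyperbolic and residually finite, geodesic rays diverge, and one of two conditions on the expansive set holds. In each case $\Gamma$ is Gromov hyperbolic, so Theorem \ref{thm:hyp} contains these counting results. These proofs follow Margulis and use a flow box near an expansive vector. Under the hypotheses of Theorem \ref{thm:hyp}, we do not know that such a vector exists.

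\subsubsection{Coarse methods}
Geometric group theory has given estimates up to multiplicative constants in much greater generality. Coornaert and Knieper \cite{CK} counted conjugacy classes for cocompact actions on hyperbolic spaces. Gekhtman and Yang \cite{GY} obtained \eqref{eqn:unif} for actions with a contracting element; to our knowledge, this was the best estimate available in the generality of Theorems \ref{thm:hyp}--\ref{thm:surfaces}. For word metrics on acylindrically hyperbolic groups, Ding and Yang \cite{DY} recently showed that the number of conjugacy classes meeting the ball of radius $n$ is comparable to the size of that ball divided by $n$.

\subsection{Outline of the proof}

We do not use the boundary at infinity to build measures, and the geodesic flow appears only in the last step.

\begin{enumerate}
\item \emph{Coding (\S\S\ref{sec:prelim}--\ref{sec:coding} and Appendix \ref{sec:cone}).} Using the projection complexes of \cite{BBF,BBFS}, we find a free semigroup $\cW\subset\Gamma$ whose cyclic words represent nearly all conjugacy classes, each exactly once. Length is additive on $\cW$ up to a bounded error. Lemma \ref{lem:cancel} and Proposition \ref{prop:gap} are Riemannian versions of the anchored length estimate and the growth gap of \cite{DY}.
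\item \emph{Scaling (\S\ref{sec:gibbs}).} A Gibbs measure on the shift has a Jacobian $e^{-hr}$. The function $r$ is merely measurable, as in the work of Bader and Furman \cite{BaF}, and a priori its sums agree with lengths only up to a bounded error.
\item \emph{Closing lemma (\S\ref{sec:closing}).} This is the step that replaces expansivity. Adapting the Peierls barrier of weak KAM theory \cite{Fa}, we show that $r$ is the exact eigenvalue of a measurable family of Busemann-like functions. Whenever this family nearly recurs along a word, the sum of $r$ is nearly the length of the corresponding closed geodesic, although we have no control on where that geodesic lies.
\item \emph{Mixing and counting (\S\S\ref{sec:mixing}--\ref{sec:count}).} The suspension flow under $r$ is mixing unless the lengths are arithmetic. We use the argument of Babillot \cite{Bab} and Coud\`ene \cite{Cou}, and then count in the manner of Margulis.
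\item \emph{Non-arithmeticity (\S\ref{sec:fin}).} We produce many words whose geodesics cross or nearly cross, and shorten the corners. Without conjugate points, these words come from recurrence for the Liouville measure.
\end{enumerate}

\section{Definitions and geometric preliminaries}\label{sec:prelim}

\subsection{Standing assumptions}

Geodesics in $X$ are always minimizing and have unit speed. Fix $o\in X$ and let $\Delta=\operatorname{diam}M$. For $x,y\in\Gamma$ put $d(x,y)=d(xo,yo)$ and $|x|=d(1,x)$. A \emph{track} of a geodesic $c$ is a function $\tau\mapsto x(\tau)\in\Gamma$ with $d(x(\tau)o,c(\tau))\le\Delta$. If $c$ runs from $xo$ to $yo$, we take its tracks to run from $x$ to $y$. The letter $C$ denotes positive constants that may change from line to line.

An \emph{axis} of $\gamma\in\Gamma$ is a geodesic line that $\gamma$ translates by a positive amount $\ell(\gamma)$. We assume the following.
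\begin{enumerate}
\item[(A1)] Every $\gamma\neq1$ has an axis.
\item[(A2)] $\Gamma$ is not virtually cyclic, and either it is acylindrically hyperbolic or it has an element that is contracting on $X$.
\end{enumerate}
We refer to the last possibility as the \emph{contracting case}.

By (A1), $\Gamma$ is torsion free and
\[
\ell(\gamma)=\min_{z\in X}d(z,\gamma z)=\lim_{n\to\infty}|\gamma^n|/n.
\]
So, apart from the trivial class, $P(t)$ is the set of conjugacy classes with $\ell\le t$. Assumption (A1) is immediate without conjugate points. It holds for every metric on an orientable surface of genus at least $2$, where shortest closed geodesics lift to minimizing lines \cite{Mo,FHS}. Closed manifolds without conjugate points are aspherical, so their fundamental groups are not virtually cyclic in dimension at least $2$. Thus (A1) and (A2) hold in all four theorems.

The \emph{growth rate} of $\cB\subset\Gamma$ is $\limsup_{t\to\infty}\frac1t\log\#\{x\in\cB:|x|\le t\}$. The growth rate of $\Gamma$ is $h$. It is positive because (A2) provides a nonabelian free subgroup. We call $\cB$ \emph{thin} if its growth rate is less than $h$. Thin sets of conjugacy classes are defined in the same way, using $\ell$.

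\subsection{Standard paths}

By (A2), $\Gamma$ acts on a geodesic space with a contracting element $f$ that is weakly properly discontinuous (WPD). In the contracting case we use the action on $X$; otherwise we use an acylindrical action on a hyperbolic space. By \cite[Theorem H]{BBF}, the parallel classes of translates of an orbit of $f$ satisfy the projection axioms. Their stabilizers are virtually cyclic, hence cyclic, and we may assume that $f$ generates the stabilizer of its own class.

Let $\bY=\Gamma/\langle f\rangle$, and identify each coset with the corresponding translate of the orbit. Distinct elements of $\bY$ are not parallel, so their stabilizers intersect trivially. By \cite[Theorem 4.1]{BBFS}, there are $\theta>0$ and $\Gamma$-invariant symmetric functions $d_Y(U,Z)$, defined for $U,Z\in\bY\setminus\{Y\}$, that obey the triangle inequality and have these properties.
\begin{enumerate}
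\item[(P1)] $d_Y(U,U)\le\theta$, and $d_Y(U,Z)$ is within $\theta$ of the diameter of the nearest point projection of $U\cup Z$ to $Y$.
\item[(P2)] If $d_Y(U,Z)>\theta$, then $d_Z(U,\cdot)=d_Z(Y,\cdot)$.
\item[(P3)] Given $U$ and $Z$, only finitely many $Y$ have $d_Y(U,Z)>\theta$.
\end{enumerate}

Fix $K>2\theta$, large enough for Lemma \ref{lem:cross} below. Join distinct $U,Z\in\bY$ by an edge if $d_Y(U,Z)\le K$ for all other $Y$. An edge path $Y_0,\dots,Y_n$ is \emph{standard} if $d_{Y_i}(Y_{i-1},Y_{i+1})>K$ for $0<i<n$. By \cite[\S2 and Lemma 3.1]{BBFS}, any two vertices $U,Z$ are joined by exactly one standard path $[U,Z]$, and its interior vertices are the $Y$ with $d_Y(U,Z)>K$. Since the definition is local, subpaths of standard paths are standard. For the same reason, two standard paths can be glued when the last edge of one is the first edge of the other.

\subsection{Markers}

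Let $A=\langle f\rangle\in\bY$, and fix an oriented edge $e=(A,B)$, where $B=bA$. Its stabilizer is trivial, so we can identify $g\in\Gamma$ with the edge $ge$. We then call $g$ a \emph{marker}. Define
\begin{align*}
H^+(g)&=\{x\in\Gamma:[gA,xA]\text{ begins with }ge\},\\
H^-(g)&=\{x\in\Gamma:[xA,gB]\text{ ends with }ge\},\\
\cM(x,y)&=\{g\in\Gamma:x\in H^-(g),\ y\in H^+(g)\},
\end{align*}
and let $N(x,y)=\#\cM(x,y)$. Thus $g\in\cM(x,y)$ exactly when $[xA,yA]$ contains the oriented edge $ge$.

Write $g<g'$ if $g\ne g'$ and $[gA,g'B]$ begins with $ge$ and ends with $g'e$. By gluing, this is a left-invariant partial order. Hence $\cS=\{w\in\Gamma:1<w\}$ is a semigroup.

\begin{lemma}\label{lem:markers}
\leavevmode
\begin{enumerate}
\item[(a)] The sets $H^\pm(g)$ are disjoint, and $g\in H^-(g)$. If $g<g'$, then $g'\in H^+(g)$, $H^+(g')\subset H^+(g)$ and $H^-(g)\subset H^-(g')$.
\item[(b)] Each $\cM(x,y)$ is a finite chain. If $g<g'$, then $\cM(g,g')=\{g'':g\le g''<g'\}$.
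\item[(c)] If $g_0<g_1<g_2<g_3$, then $H^+(g_0)\cup H^-(g_3)=\Gamma$.
\item[(d)] There is a finite set $E\subset\Gamma$ such that $ExE$ meets $\cS$ for every $x\in\Gamma$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from gluing and the uniqueness of standard paths.

For (c), write $[g_0A,g_3B]=(Y_0,\dots,Y_n)$, so that $n\ge4$, and let $V=xA$. If $V=Y_2$, then $x\in H^+(g_0)$. Otherwise one of $d_{Y_2}(Y_1,V)$ and $d_{Y_2}(V,Y_3)$ exceeds $\theta$. In the first case (P2) gives $d_{Y_1}(Y_0,V)=d_{Y_1}(Y_0,Y_2)>K$, so $x\in H^+(g_0)$. In the second case, for the same reason, $[V,Y_4]$ ends with $(Y_3,Y_4)$, and gluing gives $x\in H^-(g_3)$.

Part (d) is a form of Yang's extension lemma \cite{Ya}. For $1\le i\le4$, put $g_i=f^{ik}b^{-1}$ and $g_i'=f^{ik}$. The edges $g_ie$ end at $A$, and the edges $g_i'e$ start at $A$. By (P1), if $k$ is large, then the four vertices $g_iA$ are pairwise more than $2K$ apart for $d_A$, and so are the four vertices $g_i'B$. Consider the path $[g_iA,xg_j'B]$. For each $j$, it begins with $g_ie$ for all but at most one $i$. For each $i$, it ends with $xg_j'e$ for all but at most one $j$. Finally, $g_i=xg_j'$ for at most four pairs $(i,j)$. So at least four of the sixteen pairs satisfy $g_i^{-1}xg_j'\in\cS$.
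\end{proof}

We record some consequences. By (a) and (b),
\begin{equation}\label{eqn:compare}
g,g'\in\cM(x,y)\ \text{ and }\ H^+(g)\cap H^-(g')\ne\emptyset\quad\Longrightarrow\quad g<g'.
\end{equation}
Say that $x$ is \emph{undecided} for $g$ if $x\notin H^+(g)\cup H^-(g)$. By (c), a point is undecided for at most three members of any chain. Therefore
\begin{equation}\label{eqn:triangle}
N(x,z)\le N(x,y)+N(y,z)+3,\qquad N(x,y)\le C(d(x,y)+1),
\end{equation}
where the second bound follows from the first by subdividing a geodesic. Since balls in $\Gamma$ are finite, there is also a function $\rho$ such that
\begin{equation}\label{eqn:near}
d(x,y)\le D,\ g\in\cM(x,y)\quad\Longrightarrow\quad d(g,x),\,d(g,y)\le\rho(D).
\end{equation}

Write $N(w)=N(1,w)$. Call $w\in\cS$ \emph{simple} if $N(w)=1$.

\begin{lemma}\label{lem:free}
The semigroup $\cS$ is free on its simple elements, and $w\in\cS$ has $N(w)\le C\ell(w)$ simple factors. Two elements of $\cS$ are conjugate in $\Gamma$ if and only if they are cyclic permutations of each other.
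\end{lemma}

\begin{proof}
Factorizations of $w$ in $\cS$ correspond to chains from $1$ to $w$. So Lemma \ref{lem:markers}(b) gives freeness, and the proper prefixes of $w$, including $1$, form $\cM(1,w)$. The bound follows from $kN(w)=N(w^k)\le C(|w^k|+1)$.

Suppose that $w$ and $z^{-1}wz$ lie in $\cS$, so that $(w^jz)_{j\in\Z}$ is an increasing chain. If $w^m\notin H^+(z)$, then Lemma \ref{lem:markers}(c) gives $w^jz\in\cM(w^m,w^mz)$ for $3\le j<m$, whence $N(1,z)\ge m-3$. So $w^m\in H^+(z)$ for large $m$, and similarly $w^{-m}\in H^-(z)$. Thus $z\in\cM(w^{-m},w^m)$, which means that $z$ is a power of $w$ times a prefix of $w$.
\end{proof}

\begin{lemma}\label{lem:cross}
In the contracting case there is $R_0$ such that, whenever $g\in\cM(x,y)$, every geodesic from $xo$ to $yo$ passes within $R_0$ of $go$.
\end{lemma}

\begin{proof}
We use a standard property of the contracting set $A=\langle f\rangle o$; see \cite[\S2]{Cn}. There is $\alpha_0$ such that, if $z\in A$ or the projections of $z$ and $z'$ to $A$ are more than $\alpha_0$ apart, then every geodesic from $z$ to $z'$ passes within $\alpha_0$ of the projection of $z'$.

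We may take $g=1$. Either $yA=B$ or $d_B(A,yA)>K$, so (P2) gives $d_A(yA,B)\le\theta$. Hence $yo$ projects into a fixed bounded subset of $A$. Moreover, either $xo\in A$ or $d_A(xA,yA)>K$. By (P1), the property above applies if $K>\alpha_0+5\theta$.
\end{proof}

\section{Coding the fundamental group}\label{sec:coding}

\subsection{Codes}

\begin{definition}
A set $\cA\subset\Gamma$, generating a semigroup $\cW$, is a \emph{code} if the following conditions hold.
\begin{enumerate}
\item[(C1)] $\cW$ is free on $\cA$, and two words are conjugate in $\Gamma$ if and only if they are cyclic permutations of each other.
\item[(C2)] There is $R_0$ such that for $w,w'\in\cW$, every geodesic from $o$ to $ww'o$ passes within $R_0$ of $wo$.
\item[(C3)] The number $n(w)$ of letters of $w\in\cW$ is at most $C\ell(w)$.
\item[(C4)] $\cA$ is thin, and $\cW$ has growth rate $h$.
\item[(C5)] The conjugacy classes that miss $\cW$ form a thin set.
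\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:code}
Under \textup{(A1)} and \textup{(A2)}, a code exists. In the contracting case one can take $\cW=\cS$.
\end{proposition}

We prove the second statement in this section. The general case needs one more construction, which we give in Appendix \ref{sec:cone}; it is used only for Theorem \ref{thm:acyl}.

\subsection{A growth gap}

The next two results are proved for word metrics in \cite{DY}, with all vertices of a standard path counted in place of markers. The insertion argument below is the one used there.

\begin{lemma}\label{lem:cancel}
For every $\eps>0$ there is $C_\eps$ with the following property. Let $x(\cdot)$ be a track of a geodesic $c\colon[0,T]\to X$, let $0=\tau_0<\dots<\tau_m=T$, and put $x_j=x(\tau_j)$. Then all but $\eps T+C_\eps m$ of the pairs $(j,g)$ with $g\in\cM(x_{j-1},x_j)$ satisfy
\begin{equation}\label{eqn:survive}
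x_0\in H^-(g)\quad\text{and}\quad x_j,\dots,x_m\in H^+(g).
\end{equation}
In particular, $\sum_jN(x_{j-1},x_j)\le N(x_0,x_m)+\eps T+C_\eps m$.
\end{lemma}

\begin{proof}
Refine the subdivision into $q\le T/D+m$ steps of length at most $D=12/\eps$, with track points $z_0,\dots,z_q$. Discard the at most $3m$ pairs $(j,g)$ for which $z_0$ is undecided for $g$.

For a remaining pair, let $H$ be the one of $H^\pm(g)$ that does not contain $z_0$. Exactly one of $x_{j-1},x_j$ lies in $H$. Let $z_i,\dots,z_k$ be the maximal run of consecutive points in $H$ that contains it; note that $i\ge1$. This run begins or ends between $x_{j-1}$ and $x_j$, according to the sign of $H$. Hence $(g,i)$ determines $j$, and so does $(g,k)$.

The marker $g$ belongs to one of the two chains $\cM(z_0,z_i)$ and $\cM(z_i,z_0)$. So at most $6q$ pairs have $z_{i-1}$ undecided for $g$. Likewise, at most $6q$ pairs have $k<q$ and $z_{k+1}$ undecided for $g$. Discard these too.

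If $k<q$ for a remaining pair, then by \eqref{eqn:near}, $g$ is within $\rho(D+2\Delta)$ of both $z_i$ and $z_k$. As $c$ is minimizing, $g$ is within a distance depending only on $D$ of the whole run, and hence of $x_{j-1}$ or $x_j$. For each $j$, the number of such $g$ is bounded in terms of $D$. If $k=q$, then the run contains $x_j$, so $H=H^+(g)$ and \eqref{eqn:survive} holds.

For the last assertion, note that a given $g$ occurs in at most one pair satisfying \eqref{eqn:survive}.
\end{proof}

\begin{proposition}\label{prop:gap}
There is $\eps_0>0$ such that $\cB=\{x\in\Gamma:N(x)\le\eps_0|x|\}$ is thin.
\end{proposition}

\begin{proof}
We will choose $\eps=\eps_0<1/4$ first and then $\kappa>0$. The constants $C_1,C_2$ below depend on neither. For a large integer $t$, let $\cB_t=\{x\in\cB:t-1<|x|\le t\}$, $k=\lfloor\kappa t\rfloor$ and $m=k+1$.

For each $x\in\cB_t$, fix a track of a geodesic from $o$ to $xo$. Any choice of $k$ times in $\{1,\dots,t-1\}$ gives track points $1=x_0,x_1,\dots,x_m=x$. By Lemma \ref{lem:markers}(d), we can choose $e_j,e_j'\in E$ with $w_j=e_jx_{j-1}^{-1}x_je_j'\in\cS$. Let $w=w_1\cdots w_m$. Then $|w|\le t+C_1m$. By \eqref{eqn:triangle} and Lemma \ref{lem:cancel},
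\[
N(w)=\sum_jN(w_j)\le N(x)+\eps t+(C_\eps+C_1)m\le3\eps t,
\]
provided that $(C_\eps+C_1)\kappa<\eps$.

The word $w$, the positions of the $k$ cuts among its simple factors, and the elements $e_j,e_j'$ together determine all the $x_j$. Each $x_j$ determines its time up to a bounded ambiguity. Therefore
\[
\#\cB_t\binom{t-1}{k}\le e^{h(t+C_1m)+o(t)}\binom{\lfloor3\eps t\rfloor}{k}C_2^m.
\]
This gives $\#\cB_t\le e^{ht+o(t)}(4\eps C_2e^{hC_1})^k$. Choose $\eps$ so that $4\eps C_2e^{hC_1}\le1/2$. Then $\cB$ has growth rate at most $h-\kappa\log2$.
\end{proof}

\subsection{Conjugacy classes}

\begin{lemma}\label{lem:classes}
Outside a thin set, every conjugacy class contains some $w\in\cS$ with $N(w)>\frac12\eps_0\ell(w)$.
\end{lemma}

\begin{proof}
Choose a representative $\gamma$ with an axis that passes within $\Delta$ of $o$. Then $\ell\le|\gamma|\le\ell+2\Delta$, where $\ell=\ell(\gamma)$. After discarding a thin set of classes, we may assume that $\ell$ is large and $\gamma\notin\cB$.

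Apply Lemma \ref{lem:cancel} with $\eps=\eps_0/12$ to three periods of the axis, with track points $\gamma^{-1},1,\gamma,\gamma^2$. We find more than $\eps_0\ell/2$ markers $g'\in\cM(1,\gamma)$ with $\gamma^{-1}\in H^-(g')$ and $\gamma^2\in H^+(g')$. Let $g$ be the least of them. Each $g'$ lies in $\cM(1,\gamma^2)$, and so does $\gamma g$. Moreover, $\gamma\in H^+(g')\cap H^-(\gamma g)$. By \eqref{eqn:compare}, $g\le g'<\gamma g$. Hence $w=g^{-1}\gamma g$ is as required.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:code} in the contracting case]
Let $\cA$ be the set of simple elements. Lemma \ref{lem:free} gives (C1) and (C3). Lemma \ref{lem:cross} gives (C2), because $w\in\cM(1,ww')$. All but finitely many simple elements lie in $\cB$, and $\cS$ has growth rate $h$ by Lemma \ref{lem:markers}(d); this is (C4). Lemma \ref{lem:classes} gives (C5).
\end{proof}

\section{Scaling and mixing}\label{sec:scaling}

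In \S\ref{sec:scaling} and \S\ref{sec:count}, $\cA$ is an arbitrary code. We write $\asymp$ for equality up to bounded positive factors.

\subsection{Distance kernels}

Let $F$ be the closed ball of radius $R=4R_0$ about $o$. For $w=a_1\cdots a_n\in\cW$ and $x,y\in F$, put
\[
k_w(x,y)=\min\Big\{\sum_{i=1}^nd(z_{i-1},a_iz_i):z_i\in F,\ z_0=x,\ z_n=y\Big\}.
\]
This function is $1$-Lipschitz in each variable and is at least $d(x,wy)$. Moreover,
\begin{equation}\label{eqn:kernel}
k_{ww'}(x,y)=\min_{z\in F}\big(k_w(x,z)+k_{w'}(z,y)\big),\qquad k_w(o,o)=|w|.
\end{equation}
To check the second identity, let $c$ be a geodesic from $o$ to $wo$, and let $p_i=a_1\cdots a_i$. By (C2), there are times $\tau_i$ with $d(c(\tau_i),p_io)\le R_0$. Also by (C2), $|p_j|\ge|p_i|-R_0$ for $j>i$, so $\tau_j\ge\tau_i-3R_0$. Hence the points $c(\max_{j\le i}\tau_j)$ occur in order and lie in $p_iF$, as needed.

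It follows that
\begin{equation}\label{eqn:quasi}
|w|+|w'|-2R\le|ww'|\le|w|+|w'|,\qquad|w|-2R\le\ell(w)\le|w|.
\end{equation}

For $u,v\in C(F)$ define $\langle v,u\rangle=\min_F(v+u)$ and
\[
\cL_wu(x)=\min_{y\in F}\big(k_w(x,y)+u(y)\big),\qquad \cL_w^*v(y)=\min_{x\in F}\big(v(x)+k_w(x,y)\big).
\]
Then $\cL_{ww'}=\cL_w\cL_{w'}$ and $\langle v,\cL_wu\rangle=\langle\cL_w^*v,u\rangle$. These operators commute with infima and with the addition of constants, and they do not increase distances in the supremum norm $\|\cdot\|$. For fixed $u$, the functions $\cL_wu-|w|$ are $1$-Lipschitz and uniformly bounded.

\subsection{A Gibbs measure}\label{sec:gibbs}

By (C4), we can fix $s_0\in(0,h)$ larger than the growth rate of $\cA$. For $s\ge s_0$, the sums $Z_n(s)=\sum_{w\in\cA^n}e^{-s|w|}$ are finite. By \eqref{eqn:quasi}, the limit $\Pi(s)=\lim\frac1n\log Z_n(s)$ exists, and
\[
e^{-2Rs}e^{n\Pi(s)}\le Z_n(s)\le e^{n\Pi(s)}.
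\]
The function $\Pi$ is convex, hence continuous near $h$. Since $\cW$ has growth rate $h$, we have $\Pi(s)<0$ for $s>h$ and $\Pi(s)\ge0$ for $s_0\le s<h$. Therefore $\Pi(h)=0$ and $Z_n(h)\asymp1$.

Give the words $w'\in\cA^{2m}$ probabilities proportional to $e^{-h|w'|}$. Let $\mu_m[w]$ be the probability that $w$ occurs in $w'$ starting at a position chosen uniformly among the first $m$. Then $\mu_m[w]\asymp e^{-h|w|}$ for $n(w)\le m$. Pass to a subsequential limit as $m\to\infty$, using dominated convergence for sums over letters. We obtain a shift-invariant probability measure $\mu$ on $\Omega=\cA^\Z$ whose cylinders satisfy
\begin{equation}\label{eqn:gibbs}
\mu[w]\asymp e^{-h|w|}.
\end{equation}

Write points of $\Omega=\Omega^-\times\Omega^+$ as $(\alpha,\omega)$, where $\alpha$ is the past and $\omega$ is the future. The shift is $\sigma(\alpha,a\omega)=(\alpha a,\omega)$. Let $\mu^\pm$ be the marginals of $\mu$. By \eqref{eqn:quasi} and \eqref{eqn:gibbs}, $\mu$ is equivalent to $\mu^-\otimes\mu^+$, and $\mu^+(wD)\asymp e^{-h|w|}\mu^+(D)$ for Borel sets $D\subset\Omega^+$.

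Define $r$ on $\Omega^+$ by letting $e^{-hr(a\omega)}$ be the Jacobian of $\omega\mapsto a\omega$. Let $r_n=\sum_{j=0}^{n-1}r\circ\sigma^j$, and write $r(w,\omega)=r_{n(w)}(w\omega)$. After removing a null set, we have
\begin{equation}\label{eqn:jac}
\mu^+(wD)=\int_De^{-hr(w,\omega)}\,d\mu^+(\omega),\qquad\big|r(w,\omega)-|w|\big|\le C.
\end{equation}
Invariance gives $\sum_ae^{-hr(a\omega)}=1$. As $h>0$, there are at least two letters, so $r>0$. The mean $\bar r=\int r\,d\mu^+$ is finite because $\cA$ is thin. By (C3),
\begin{equation}\label{eqn:linear}
r_n\ge n/C-C.
\end{equation}
Define $r^-$ on $\Omega^-$ in the same way, from the Jacobians of the maps $\alpha\mapsto\alpha a$.

\subsection{A closing lemma}\label{sec:closing}

\begin{lemma}\label{lem:eigen}
There are measurable maps $\omega\mapsto u_\omega$ and $\alpha\mapsto v_\alpha$ into a compact subset of $C(F)$ such that, almost everywhere,
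\[
\cL_au_\omega=u_{a\omega}+r(a\omega),\qquad \cL_a^*v_\alpha=v_{\alpha a}+r^-(\alpha a).
\]
\end{lemma}

\begin{proof}
For $\omega=a_1a_2\cdots$, let
\[
u^n_\omega(x)=k_{a_1\cdots a_n}(x,o)-r_n(\omega),\qquad u_\omega=\liminf_{n\to\infty}u^n_\omega.
\]
By \eqref{eqn:kernel} and \eqref{eqn:jac}, these functions are $1$-Lipschitz and uniformly bounded, and $\cL_au^n_\omega=u^{n+1}_{a\omega}+r(a\omega)$. Since $\cL_a$ commutes with infima,
\[
\cL_a\inf_{n\ge m}u^n_\omega=\inf_{n\ge m+1}u^n_{a\omega}+r(a\omega).
\]
As $m\to\infty$, both infima converge uniformly, by equicontinuity. This gives the first identity. The construction of $v_\alpha$ is symmetric.
\end{proof}

\begin{corollary}\label{cor:closing}
For almost every $\omega$ and every $w\in\cW$,
\[
|\ell(w)-r(w,\omega)|\le\|u_{w\omega}-u_\omega\|.
\]
\end{corollary}

\begin{proof}
Let $\delta$ be the right-hand side. Lemma \ref{lem:eigen} gives $\|\cL_wu_\omega-u_\omega-r(w,\omega)\|=\delta$. By induction,
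\[
\|\cL_w^ju_\omega-u_\omega-jr(w,\omega)\|\le j\delta.
\]
Now use $\cL_w^ju_\omega=|w^j|+O(1)$, divide by $j$, and let $j\to\infty$.
\end{proof}

Put $G(\alpha,\omega)=\langle v_\alpha,u_\omega\rangle$. Evaluating $\langle v_\alpha,\cL_au_\omega\rangle$ in two ways gives
\begin{equation}\label{eqn:G}
G(\alpha,a\omega)+r(a\omega)=G(\alpha a,\omega)+r^-(\alpha a).
\end{equation}

\subsection{Mixing}\label{sec:mixing}

Define $S$ on $\Omega\times\R$ by $S(\alpha,a\omega,s)=(\alpha a,\omega,s-r(a\omega))$. It preserves $\mu\otimes ds$, and the quotient by $S$ has mass $\bar r$. Let $\cH$ be the $L^2$ space of this quotient, whose elements we regard as $S$-invariant functions. Translation by $t$ in the last coordinate defines unitary operators $U_t$ on $\cH$. By \eqref{eqn:linear}, each set $\Omega\times[-L,L]$ covers its image in the quotient with bounded multiplicity.

Call the code \emph{arithmetic} if $\ell(\cW)\subset\beta\Z$ for some $\beta>0$.

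\begin{proposition}\label{prop:mixing}
If the code is not arithmetic, then this flow is mixing.
\end{proposition}

\begin{proof}
Let $\cH^+\subset\cH$ be the closed subspace of functions of the form $\Phi^+(\omega,s)$. Let $\cH^-$ be the closed subspace of functions of the form $\Phi^-(\alpha,s+G(\alpha,\omega))$.

\emph{Step 1: $\cH^+\cap\cH^-$ consists of constants.} Let $\Phi$ lie in the intersection. After convolving in $s$, we may assume that $\Phi^\pm$ are continuous in $s$. Lemma \ref{lem:eigen} gives $\langle v_\alpha,\cL_wu_\omega\rangle=G(\alpha,w\omega)+r(w,\omega)$. So by $S$-invariance, for $\mu^-\otimes\mu^+$-almost every $(\alpha,\omega)$ we have
\[
\Phi^+(\omega,s)=\Phi^+\big(w\omega,s+r(w,\omega)\big)=\Phi^-\big(\alpha,s+\langle v_\alpha,\cL_wu_\omega\rangle\big)
\]
for all $s$ and all $w$. If $\Phi^-(\alpha,\cdot)$ is constant for almost every $\alpha$, then $\Phi$ is constant by Fubini's theorem.

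Otherwise, we can fix such a pair $(\alpha,\omega)$ for which the periods of $\Phi^-(\alpha,\cdot)$ lie in a discrete group $\beta\Z$. Write $u=u_\omega$ and $v=v_\alpha$. Then all the numbers $\langle v,\cL_wu\rangle$, $w\in\cW$, are congruent modulo $\beta$. By the Arzel\`a--Ascoli theorem there is an integer $J$ such that, for every $w$, there are $1\le i<j\le J$ and $\kappa\in\R$ with
\[
\|\cL_w^ju-\cL_w^iu-\kappa\|<\beta/2.
\]
For every $n\ge0$, the difference $\langle v,\cL_w^{n+j}u\rangle-\langle v,\cL_w^{n+i}u\rangle$ is then a multiple of $\beta$ at distance less than $\beta/2$ from $\kappa$. So it does not depend on $n$. Since $\langle v,\cL_w^nu\rangle=|w^n|+O(1)$, it equals $(j-i)\ell(w)$. Thus $\ell(\cW)\subset(\beta/J!)\Z$, contrary to hypothesis.

\emph{Step 2: weak limits.} Let $Q$ be a weak operator limit of $U_{t_k}$, where $t_k\to+\infty$. Take a bounded function $\xi$ on $\Omega$ that depends on finitely many coordinates, and $\psi\in C_c(\R)$. Let $\Phi=\sum_{n\in\Z}(\xi\otimes\psi)\circ S^n$. Such functions are bounded and span a dense subspace of $\cH$.

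Choose $n_0\ge1$ so that $\xi\circ\sigma^n$ depends only on $\omega$ for $n\ge n_0$. On $\Omega\times[-L,L]$, the terms of $U_t\Phi$ with $n\ge n_0$ do not involve $\alpha$. The other terms vanish outside a set $\{r_{n_0}\ge t-O(1)\}$, whose measure tends to $0$. Hence $Q\Phi\in\cH^+$, and so the range of $Q$ lies in $\cH^+$.

By \eqref{eqn:G}, in the coordinate $s'=s+G$ the map $S^{-1}$ becomes
\[
(\alpha a,\omega,s')\mapsto(\alpha,a\omega,s'+r^-(\alpha a)).
\]
So the same argument shows that $Q^*=\lim U_{-t_k}$ has range in $\cH^-$. Now $Q$ commutes with every $U_t$, and hence with $Q^*$. Therefore $Q^*Q=QQ^*$ has range in $\cH^+\cap\cH^-$. If $\Phi$ has mean zero, Step 1 gives $\|Q\Phi\|_{\cH}^2=(Q^*Q\Phi,\Phi)_{\cH}=0$. As $Q$ was an arbitrary limit, $U_t\Phi\to0$ weakly.
\end{proof}

\begin{corollary}\label{cor:renewal}
If the code is not arithmetic, then $\mu$ is ergodic. Moreover, for bounded measurable $\xi,\eta$ on $\Omega^+$ and $\psi\in C_c(\R)$,
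\begin{multline*}
\lim_{t\to\infty}e^{-ht}\sum_{w\in\cW}\int\xi(w\omega)\,\eta(\omega)\,\psi\big(r(w,\omega)-t\big)\,d\mu^+(\omega)\\
=\frac{\mu^+(\xi)\,\mu^+(\eta)}{\bar r}\int\psi(s)e^{hs}\,ds.
\end{multline*}
\end{corollary}

\begin{proof}
Ergodicity of the flow implies that of its base. Put $\chi(s)=\psi(s)e^{hs}$. By \eqref{eqn:jac}, the expression under the limit equals
\[
\sum_{n\ge1}\int\xi\cdot(\eta\circ\sigma^n)\cdot\chi(r_n-t)\,d\mu^+.
\]
Suppose first that $\chi(y)=\int\chi_1(s)\chi_2(s-y)\,ds$ with $\chi_1,\chi_2\in C_c(\R)$. For large $t$, this sum is then the correlation at time $t$ of the $S$-periodizations of $\xi\otimes\chi_1$ and $\eta\otimes\chi_2$, so Proposition \ref{prop:mixing} gives the limit. A general $\chi$ is a uniform limit of such functions with supports in a fixed interval. By \eqref{eqn:linear}, the number of nonzero terms in the integrand is uniformly bounded, so the limit formula persists.
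\end{proof}

\section{Counting with the code}\label{sec:count}

\subsection{Uniform bounds}

By \eqref{eqn:jac} and \eqref{eqn:linear}, almost every $\omega$ has boundedly many prefixes $w$ with $|w|\in[t,t+1]$. So \eqref{eqn:gibbs} gives, for any word $p$, possibly empty,
\begin{equation}\label{eqn:upper}
\#\{w\in\cW:w\text{ begins with }p,\ |w|\in[t,t+1]\}\le Ce^{ht}\mu[p].
\end{equation}
The number of words with $|w|\le t$ and $n(w)\le\kappa t$ is at most $e^{s_0t}\sum_{n\le\kappa t}Z_n(s_0)$. Hence, for small $\kappa>0$,
\begin{equation}\label{eqn:few}
\{w\in\cW:n(w)\le\kappa|w|\}\ \text{ is thin}.
\end{equation}
By \eqref{eqn:quasi}, the proper powers in $\cW$ also form a thin set. Every other word $w$ has exactly $n(w)$ cyclic permutations. So (C1) and (C5) give some $h'<h$ with
\begin{equation}\label{eqn:sum}
\#P(t)=\sum_{w\in\cW,\ \ell(w)\le t}\frac1{n(w)}+O(e^{h't}).
\end{equation}

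\begin{proposition}\label{prop:unif}
If a code exists, then \eqref{eqn:unif} holds.
\end{proposition}

\begin{proof}
The upper bound follows from \eqref{eqn:upper}--\eqref{eqn:sum}. For the lower bound, consider the shortest prefix $wa$ of $\omega$ with $|wa|>t$, where $a\in\cA$ and $w$ may be empty. Then $|w|\le t$ and $|a|>t-|w|$. The corresponding cylinders cover almost all of $\Omega^+$. Also $\sum_{|a|>\tau}e^{-h|a|}\le Ce^{-(h-s_0)\tau}$. Therefore
\[
1\le C\sum_{|w|\le t}e^{-h|w|}e^{-(h-s_0)(t-|w|)}.
\]
By \eqref{eqn:upper}, the words with $|w|<t-L$ contribute at most $1/2$ to the right-hand side when $L$ is a large constant. So at least $e^{ht}/C$ words have $|w|\le t$. Now apply (C3) and \eqref{eqn:sum}.
\end{proof}

\subsection{Asymptotic estimates}

\begin{proposition}\label{prop:asymp}
If a non-arithmetic code exists, then \eqref{eqn:margulis} holds.
\end{proposition}

\begin{proof}
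Fix $\psi\in C_c(\R)$, and let $I(\psi)=\int\psi(s)e^{hs}\,ds$. We first show that
\begin{equation}\label{eqn:trace}
e^{-ht}\sum_{w\in\cW}\psi(\ell(w)-t)\longrightarrow I(\psi)/\bar r.
\end{equation}
Let $\delta>0$, and let $\delta'$ be the largest oscillation of $\psi$ on an interval of length $2\delta$. The map $\omega\mapsto u_\omega$ is measurable and has values in a compact set. So there are an integer $q$ and functions $u_p\in C(F)$, for $p\in\cA^q$, such that the sets
\[
D_p=\{\omega\in[p]:\|u_\omega-u_p\|>\delta\}
\]
have total measure less than $\delta$.

Let $\cW_p$ be the set of words that begin with $p$. If $w\in\cW_p$ and $\omega\in[p]$, then $w\omega\in[p]$. By Corollary \ref{cor:closing}, $|\ell(w)-r(w,\omega)|$ is always bounded, and it is at most $2\delta$ unless $\omega$ or $w\omega$ lies in $D_p$. Hence
\begin{multline*}
\big|\psi(\ell(w)-t)-\psi(r(w,\omega)-t)\big|\\
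\le\Big(\delta'+2\|\psi\|\big(\mathbf 1_{D_p}(\omega)+\mathbf 1_{D_p}(w\omega)\big)\Big)\,\psi_0(r(w,\omega)-t),
\end{multline*}
where $\psi_0\ge0$ is a function in $C_c(\R)$ that depends only on $\psi$.

Average this over $\omega\in[p]$, sum over $w\in\cW_p$, and apply Corollary \ref{cor:renewal} with $\xi,\eta\in\{\mathbf 1_{[p]},\mathbf 1_{D_p}\}$. Words with fewer than $q$ letters form a thin set and can be ignored throughout. We obtain
\[
\limsup_{t\to\infty}\Big|e^{-ht}\sum_{w\in\cW_p}\psi(\ell(w)-t)-\mu[p]\frac{I(\psi)}{\bar r}\Big|\le C\big(\delta'\mu[p]+\mu^+(D_p)\big),
\]
with $C$ independent of $p$ and $\delta$. By \eqref{eqn:upper} and dominated convergence, we can sum over $p$. Letting $\delta\to0$ proves \eqref{eqn:trace}.

Next fix $\eps>0$, and consider the words that contribute to \eqref{eqn:trace} and have $|n(w)\bar r/t-1|>\eps$. Their cylinders overlap boundedly. They lie in the set of $\omega$ for which $r_n(\omega)=t+O(1)$ for some $n$ with $|n\bar r/t-1|>\eps$. By the ergodic theorem, the measure of this set tends to $0$. So by \eqref{eqn:gibbs} there are $o(e^{ht})$ such words. By \eqref{eqn:few}, the weight $t/n(w)$ is bounded on them outside a thin set. Thus \eqref{eqn:trace} gives
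\[
te^{-ht}\sum_{w\in\cW}\frac{\psi(\ell(w)-t)}{n(w)}\longrightarrow I(\psi).
\]
Approximating the indicator function of $(-1,0]$ and using \eqref{eqn:sum}, we get
\[
\#P(t)-\#P(t-1)\sim(1-e^{-h})\frac{e^{ht}}{ht}.
\]
Summing over $t,t-1,t-2,\dots$ gives \eqref{eqn:margulis}.
\end{proof}

\section{Completion of the proofs}\label{sec:fin}

\begin{proof}[Proof of Theorem \ref{thm:acyl}]
A code exists by Proposition \ref{prop:code}, so Proposition \ref{prop:unif} gives \eqref{eqn:unif}. If the code is not arithmetic, then Proposition \ref{prop:asymp} gives the first alternative. If it is arithmetic, then (C5) gives the second. The second alternative implies $\#P(k\beta+\beta/2)/\#P(k\beta)\to1$, which contradicts \eqref{eqn:margulis}.
\end{proof}

For the other theorems we are in the contracting case, since every nontrivial element is contracting when $\Gamma$ is Gromov hyperbolic. We take $\cW=\cS$, and it remains to rule out arithmeticity.

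\begin{lemma}\label{lem:criterion}
Suppose that for every $m$ there are $w_1,\dots,w_m\in\cW$ with $\ell(w_iw_j)<\ell(w_i)+\ell(w_j)$ whenever $i\ne j$. Then the code is not arithmetic.
\end{lemma}

\begin{proof}
Suppose that $\ell(\cW)\subset\beta\Z$. The functions $k_w-\ell(w)$ form a precompact subset of $C(F\times F)$. So if $m$ is large, two of the given words, say $w$ and $w'$, have such functions at distance at most $\beta/2$. Comparing $k_{(ww')^j}$ with $k_{w^{2j}}$ by \eqref{eqn:kernel} gives $|\ell(ww')-\ell(w)-\ell(w')|\le\beta/2$. This number lies in $\beta\Z$, so it is zero, a contradiction.
\end{proof}

\subsection{Manifolds without conjugate points}

Let $\phi^t$ be the geodesic flow on the unit tangent bundle $SX$, and let $c_v$ be the geodesic determined by $v\in SX$. In this subsection $M$ has no conjugate points, so every $c_v$ is minimizing.

\begin{lemma}\label{lem:open}
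There are $L>0$ and a nonempty open set $O\subset SX$ with the following property. If $v\in O$, $T\ge2L$ and $\phi^Tv\in\gamma_*O$, then $\gamma\in\cS$.
\end{lemma}

\begin{proof}
Fix $w\in\cS$ and a large integer $k$. By Lemma \ref{lem:cross}, the geodesic from $w^{-k}o$ to $w^ko$ passes within $R_0$ of $o$. Let $v_0$ be its tangent vector at such a point, so that $c_{v_0}(\pm L_\pm)=w^{\pm k}o$ with $L_\pm$ large. Let $O$ consist of the vectors $v$ for which $d(c_v(\tau),c_{v_0}(\tau))<1$ at $\tau=-L_-,0,L_+$. Put $L=\max L_\pm$.

Let $x(\cdot)$ be any track of $c_v$, where $v\in O$. We claim that $x=x(\tau)$ lies in $H^+(1)$ for $\tau\ge L$. If not, then $x\in H^-(w^3)$ by Lemma \ref{lem:markers}(c), so $w^3\in\cM(x,w^k)$. Lemma \ref{lem:cross} then gives
\[
d(x,w^3)\le d(x,w^k)+R_0\le\tau-L_++\Delta+1+R_0.
\]
Since $c_v$ is minimizing, we also have $d(x,w^3)\ge\tau-\Delta-1-R_0-|w^3|$. These inequalities are incompatible when $k$ is large, which proves the claim. In the same way, $x(\tau)\in H^-(1)$ for $\tau\le-L$.

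Apply the same conclusions to the vector $\gamma_*^{-1}\phi^Tv\in O$. We find that $1$ and $\gamma$ lie in $\cM(x(-L),x(T+L))$, and that $x(L)\in H^+(1)\cap H^-(\gamma)$. By \eqref{eqn:compare}, $1<\gamma$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:hyp} and \ref{thm:contracting}]
Let $b_v(y)=\lim_{\tau\to\infty}(d(y,c_v(\tau))-\tau)$ be the Busemann function of $v$. It is $1$-Lipschitz in $y$ and Borel in $v$. Shrink $O$ so that it injects into $SM$. Apply Poincar\'e recurrence for the Liouville measure to the preimages of a countable basis under the map $v\mapsto(v,b_v|_F)\in O\times C(F)$. It shows that almost every $v\in O$ is \emph{recurrent} in the following sense: there are sequences $T\to\infty$ and $\gamma\in\Gamma$ along which
\[
v':=\gamma_*^{-1}\phi^Tv\to v\quad\text{and}\quad b_{v'}\to b_v\ \text{ uniformly on }F.
\]
By Lemma \ref{lem:open}, $\gamma\in\cS$ eventually. Since $b_{v'}(y)=b_v(\gamma y)+T$, for $x,y\in F$ we have
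\[
k_\gamma(x,y)\ge d(x,\gamma y)\ge b_v(x)-b_v(\gamma y)=T+b_v(x)-b_v(y)+o(1).
\]
Iterating with \eqref{eqn:kernel} gives
\begin{equation}\label{eqn:lower-length}
\ell(\gamma)\ge T-o(1).
\end{equation}

By Fubini's theorem, and because $\dim M\ge2$, some point $z\in X$ carries infinitely many recurrent vectors. Fix $m$ distinct ones, $v_1,\dots,v_m$, with geodesics $c_i$ and return data $T_i,\gamma_i$. A broken geodesic with a corner is not minimizing, so there is $\delta>0$ with $d(c_i(-1),c_j(1))\le2-\delta$ for $i\ne j$. Along the return sequences, $\gamma_i^{-1}c_i(T_i-1)\to c_i(-1)$ and $\gamma_j^{-1}c_j(T_j)\to z$. Therefore
\begin{align*}
\ell(\gamma_i\gamma_j)&\le d(z,c_i(T_i-1))+d(c_i(T_i-1),\gamma_ic_j(1))+d(c_j(1),\gamma_jz)\\
&\le T_i+T_j-\delta+o(1).
\end{align*}
By \eqref{eqn:lower-length}, far enough along the sequences, $\gamma_1,\dots,\gamma_m$ satisfy the hypothesis of Lemma \ref{lem:criterion}. Proposition \ref{prop:asymp} completes the proof.
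\end{proof}

\subsection{Arbitrary metrics on surfaces}

\begin{proof}[Proof of Theorem \ref{thm:surfaces}]
Here $X$ is Gromov hyperbolic and its boundary is a circle. Write $w^+$ and $w^-$ for the attracting and repelling fixed points of $w$. Boundary stabilizers are cyclic and $\cS$ grows exponentially, so the sets $\{w^+:w\in\cS\}$ and $\{w^-:w\in\cS\}$ are infinite. By (C2), the Gromov products at $o$ between points of the first set and points of the second are bounded. Thus the two sets have disjoint closures.

Given $m$, we can therefore choose $p_i,q_i\in\cS$ so that the $2m$ points
\[
p_1^+,\dots,p_m^+,\ q_1^-,\dots,q_m^-
\]
are distinct and occur in this cyclic order. Let $w_i=p_i^kq_i^k$. By (C2), $w_i^+\to p_i^+$ and $w_i^-\to q_i^-$ as $k\to\infty$. So for large $k$ and $i\ne j$, the axes of $w_i$ and $w_j$ have linked endpoints and cross at some point $z$. The path from $w_j^{-1}z$ to $z$ to $w_iz$ along these axes has a corner. Hence
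\[
\ell(w_iw_j)\le d(w_j^{-1}z,w_iz)<\ell(w_i)+\ell(w_j).
\]
Now apply Lemma \ref{lem:criterion} and Proposition \ref{prop:asymp}.
\end{proof}

\appendix
\section{A code without a contracting element}\label{sec:cone}

We prove the general case of Proposition \ref{prop:code}. Geodesics may now cross a marker at a great distance from it, so (C2) can fail for $\cS$. We remedy this by cutting words only where a cone condition holds. The idea is borrowed from Ornstein--Zernike theory \cite{CIV}.

Let $w\in\cS$ have $n=N(w)$ simple factors and prefixes $1=p_0<\dots<p_n=w$. Given $\Lambda>0$, say that an index $i$
\begin{itemize}
\item \emph{looks forward} if $d(p_i,H^+(p_k))\le\Lambda(k-i+1)$ for $i\le k<n$;
\item \emph{looks backward} if $d(p_i,H^-(p_k))\le\Lambda(i-k)$ for $0\le k<i$.
\end{itemize}
Call $w$ \emph{good} if $0$ looks forward and $n$ looks backward. The first of these conditions passes to prefixes of $w$, and the second to suffixes.

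\begin{lemma}\label{lem:cuts}
For every $\eps>0$ there is $\Lambda$ such that, for each $w\in\cS$, all but $\eps(|w|+1)$ of the indices $0<i<n$ look both ways.
\end{lemma}

\begin{proof}
Let $T=\lceil|w|\rceil$, and let $x_0=1,\dots,x_T=w$ be equally spaced points of a track of a geodesic from $o$ to $wo$. For $0\le k<n$, let $t_k\ge1$ be the first $t$ with $x_t\in H^+(p_k)$. Put $t_k=1$ for $k<0$. The sequence $(t_k)$ is nondecreasing. By Lemma \ref{lem:markers}(c), the point $y_k=x_{t_{k-3}-1}$ lies in $H^-(p_k)$.

Let $\lambda=2/\eps$. By the one-sided maximal inequality, applied in each direction, all but $2T/\lambda$ indices $i$ satisfy $|t_k-t_i|\le\lambda|k-i|$ for every $k<n$. For such an $i$, we have $p_i\in\cM(y_i,x_{t_i})$ and $d(y_i,x_{t_i})\le3\lambda+1+2\Delta$. By \eqref{eqn:near}, $d(p_i,x_{t_i})$ is bounded in terms of $\lambda$. The points $x_{t_k}$ and $y_k$ now show that $i$ looks both ways, for some $\Lambda$ depending only on $\lambda$.
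\end{proof}

Fix $\Lambda$ corresponding to $\eps=\eps_0/2$. Let $\cW$ be the semigroup generated by the good words. Let $\cA$ be the set of good words that are not products of two or more good words. Then $\cA$ generates $\cW$, and (C3) follows from Lemma \ref{lem:free}. We verify the other conditions in turn.

\begin{proof}[Proof of \textup{(C1)}]
Suppose that a bi-infinite sequence of simple elements is cut into elements of $\cA$ in two ways. Superimpose the two sets of cuts. Each resulting piece is a prefix of a good word and a suffix of a good word, so it is good. By the definition of $\cA$, the two sets of cuts must coincide. Applying this to periodic sequences and using Lemma \ref{lem:free} gives (C1).
\end{proof}

\begin{proof}[Proof of \textup{(C2)}]
We start with a tracking estimate. Let $x(\cdot)$ be a track of a geodesic of length $T$, and let $D>0$. Subdivide it into $\lceil T/D\rceil$ equal steps. Each interior subdivision point is undecided for at most three markers of $\cM(x(0),x(T))$. Every other marker is crossed within a single step. Writing $\rho_D=\rho(D+2\Delta)$, we conclude from \eqref{eqn:near}:
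\begin{enumerate}
\item[($*$)] For all but $3T/D$ markers $g\in\cM(x(0),x(T))$, both $H^-(g)$ and $H^+(g)$ contain a track point within $\rho_D$ of $g$.
\end{enumerate}

Let $w$ be good, with $n=N(w)$. There are $y\in H^+(p_{n-1})$ and $y'\in H^-(1)$ with $|y|\le\Lambda n$ and $d(y',w)\le\Lambda n$. The markers $p_0,\dots,p_{n-1}$ lie in both $\cM(1,y)$ and $\cM(y',w)$. By ($*$) with $D=7\Lambda$, one of them lies boundedly close to both geodesics. Hence $|w|\le\Lambda'N(w)$ for a constant $\Lambda'\ge\Lambda$.

Now let $w$ be a product of good words, with $n=N(w)$, and let $0<i<n$ be the index of a junction between two of the factors. By the triangle inequality, $i$ looks both ways with constant $\Lambda'$. Also $|p_i|\le\Lambda'i$ and $d(p_i,w)\le\Lambda'(n-i)$. Let $L=4\Lambda'$, and fix a track of a geodesic $c$ from $o$ to $wo$. Consider the following statement.
\begin{enumerate}
\item[($S_m$)] There are track points $x^-\in H^-(p_{\max(i-m,0)})$ and $x^+\in H^+(p_{\min(i+m,n-1)})$, both within $Lm$ of $p_i$.
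\end{enumerate}
It holds for $m\ge n$, with $x^-=1$ and $x^+=w$. We show that ($S_{2m}$) implies ($S_m$) whenever $m$ exceeds a constant that is independent of $w$. Descending through powers of $2$ then proves that $c$ passes boundedly close to $p_io$.

Let $x^\pm$ be given by ($S_{2m}$). We construct the new $x^+$; the construction of the new $x^-$ is symmetric. If $i+2m\ge n$, take $w$ itself. Otherwise choose $y\in H^+(p_{i+2m})$ with $d(p_i,y)\le3\Lambda'm$. The markers $p_{i+m},\dots,p_{i+2m}$ lie in both $\cM(x^-,x^+)$ and $\cM(p_i,y)$. The part of $c$ between $x^-$ and $x^+$ has length at most $4Lm+2\Delta$.

Apply ($*$) to this segment and to a geodesic from $p_io$ to $yo$. If $D$ is large in terms of $\Lambda'$ and $\Delta$, there are fewer than $m$ exceptions in total. So some $p_k$ with $i+m\le k\le i+2m$ is within $\rho_D$ of the second track, and also within $\rho_D$ of a track point $x$ of $c$ that lies in $H^+(p_k)\subset H^+(p_{i+m})$. Then
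\[
d(p_i,x)\le3\Lambda'm+\Delta+2\rho_D\le Lm
\]
as soon as $m\ge(\Delta+2\rho_D)/\Lambda'$.
\end{proof}

\begin{proof}[Proof of \textup{(C4)} and \textup{(C5)}]
If an interior index of a good word looks both ways, then the word splits there into two good words. So Lemma \ref{lem:cuts} gives $N(a)\le1+\frac12\eps_0(|a|+1)$ for $a\in\cA$. By Proposition \ref{prop:gap}, $\cA$ is thin.

Suppose that $w\in\cS$ has $n=N(w)>\frac12\eps_0\ell(w)$. Apply Lemma \ref{lem:cuts} to $w^m$. Since $|w^m|/m\to\ell(w)$, for large $m$ some index in $[n,(m-1)n]$ looks both ways. The cyclic permutation $w'$ of $w$ that starts at this index is good. Together with Lemma \ref{lem:classes}, this proves (C5).

Finally, the previous paragraph applies to every $w\in\cS\setminus\cB$, and this set has growth rate $h$. By (C2), $|w'|\le\ell(w')+2R_0\le|w|+2R_0$. Each $w'$ arises from at most $N(w')\le C(|w'|+1)$ words $w$. Hence $\cW$ has growth rate $h$.
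\end{proof}

\end{document}
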